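\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\title{Exceptional collections on moduli stacks of genus one curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

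\begin{document}

\begin{abstract}
We prove that the stack of stable $n$-pointed curves of genus one has a full exceptional collection if and only if $n\le 10$. As an application, its algebraic K-theory is a finite free module over that of $\bC$ in this range. For $n=11$ there is an exceptional collection whose complement is the derived category of a Calabi--Yau stack.

Along the way, we show that the derived category of a Kuga--Sato stack does not depend on the chosen minimal compactification.
\end{abstract}

\maketitle

\section{Introduction}

A full exceptional collection on a smooth projective variety or stack gives a basis of its Grothendieck group. It also reduces higher K-theory, and every other additive invariant, to the case of a point. The spaces $\Mb_{0,n}$ have such collections because they are iterated blowups \cite{MS}, and Castravet and Tevelev found one that is invariant under permuting the markings \cite{CT}.

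In positive genus the stack structure matters, and even the Grothendieck group is rarely known. Arena, Cela, Landi and Pernice \cite{ACLP} prove a formula for the K-theory of a weighted blowup and apply it to $\Mb_{1,2}$, using Inchiostro's description of that stack \cite{Inc}. The only other cases of positive genus that they list are $\Mb_{1,1}$ and the stacks $\mathcal M_2$, $\Mb_2$ treated in \cite{EH}. Together with Li's semiorthogonal decomposition \cite{Li}, Inchiostro's description also gives a full exceptional collection on $\Mb_{1,2}$.

More is known about Chow rings. Belorousski \cite{Bel} used plane cubics to show that $\Mb_{1,n}$ is rational, with tautological rational Chow ring, for $n\le10$. Battistella and Di Lorenzo \cite{BD1,BD2} computed the integral Chow rings for $n\le6$ by means of Smyth's compactifications, some of which are singular once $n\ge7$.

Our main result, proved in \S\ref{sub:proof}, settles the existence of full exceptional collections in genus one.

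\begin{Thm}\label{thm:main}
Over $\bC$, the bounded derived category of coherent sheaves on the stack $\Mb_{1,n}$ has a full exceptional collection if and only if $n\le10$. The same holds for every Hassett stack $\Mb_{1,\mathbf a}$ of genus one curves with $n$ weighted markings.
\end{Thm}

The obstruction for $n\ge11$ is the classical holomorphic $11$-form, so the content of the theorem is existence. We do not claim that the collection is strong or symmetric, and we do not give a presentation of the Grothendieck ring.

The proof reduces to compactified fibre powers of the universal elliptic curve. We realize the $r$-th power as a GIT quotient of a variety of plane cubics with $r$ marked points. The canonical class of this variety is $(r-10)H$, where $H$ is the hyperplane class of the space of cubics. For $r\le9$, lowering the weight of the cubic therefore makes the derived category smaller at every wall. The idea of following the canonical class in this way is due to Kawamata \cite{Kaw2} and to Ballard, Favero and Katzarkov \cite{BFK}.

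Two difficulties appear for $r=8,9$. First, the variety of marked cubics is singular along certain non-reduced cubics. We make these points unstable by polarizing with the quartics through the markings, rather than with the markings themselves. Second, nine points can fail to impose independent conditions on cubics. This leaves a residual category, that of a moduli stack of rational elliptic surfaces. We describe that stack as an iterated blowup of a stack of eight points in the plane.

In \S\ref{sec:app} we deduce two consequences. Let $\cH_n$ be the Hassett stack of genus one curves with $n$ markings of total weight at most $1$.

\begin{Cor}\label{cor:K}
For $n\le10$ the group $K_0(\Mb_{1,n})$ is free of finite rank and its Euler pairing is unimodular. For every smooth quasi-projective variety $Y$, the product map
\[
K_0(\Mb_{1,n})\otimes K_*(Y)\longrightarrow K_*(\Mb_{1,n}\times Y)
\]
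is an isomorphism.
\end{Cor}

\begin{Cor}\label{cor:CY}
For every $n$, the derived category of $\Mb_{1,n}$ has a semiorthogonal decomposition into exceptional objects and copies of the derived categories of $\cH_m$ with $11\le m\le n$. For $n=11$ there is exactly one such copy, and $\cH_{11}$ has trivial canonical bundle.
\end{Cor}

\subsection{Outline of the paper}
In \S\ref{sec:basics} we collect the decompositions that we use and compare compactifications of fibre powers. In \S\ref{sec:plane} we construct the varieties of marked cubics and study their stability, smoothness and fixed loci. The exceptional collections are produced in \S\ref{sec:main}, and \S\ref{sec:app} contains the applications.

\subsection{Conventions}
We work over $\bC$. A \emph{projective stack} is a smooth proper Deligne--Mumford stack, possibly empty, with projective coarse space. We write $D(\cX)$ for the bounded derived category of coherent sheaves. A category \emph{satisfies} (E) if it has a full exceptional collection, and $\cX$ satisfies (E) if $D(\cX)$ does. If all components of a semiorthogonal decomposition satisfy (E), so does the whole category. Property (E) also passes to orthogonal summands, since exceptional objects are indecomposable.

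Line bundles are usually written additively, and $\bP(V)$ parametrizes lines in $V$. The space of ternary forms of degree $d$ is $V_d$. The length of a finite scheme $Z$ is $|Z|$. We say that $Z\subset\bP^2$ \emph{has $k$ collinear points} if $|Z\cap\ell|\ge k$ for some line $\ell$.

\section{Basics on Derived Categories and GIT}\label{sec:basics}

\subsection{Blowups and flips}
We use Orlov's formulas for projective bundles and smooth blowups freely; see \cite{BS} for stacks. We need three further tools.

\begin{Thm}[{\cite[Theorem 3.4]{JL}, \cite[\S7]{Jia}}]\label{thm:JL}
Let $\phi\colon\mathcal E\to\mathcal F$ be a map of vector bundles on a projective stack $\cX$, with $e=\operatorname{rk}\mathcal E-\operatorname{rk}\mathcal F\ge0$. Suppose that
\[
\mathcal Y=\{\phi(s)=0\}\subset\bP(\mathcal E),\qquad \mathcal R=\{\xi\circ\phi=0\}\subset\bP(\mathcal F^\vee)
\]
have the expected dimensions. Then $D(\mathcal Y)$ decomposes into $D(\mathcal R)$ and $e$ copies of $D(\cX)$.
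\end{Thm}

The next lemma is a case of \cite[Theorem A]{BFR}. We include the argument because we need it for stacks.

\begin{Lemma}\label{lem:flip}
Let $\cX,\cX'$ be projective stacks related by a standard flip, which replaces a $\bP^1$-bundle over $\mathcal D$ in $\cX$ by a $\bP^2$-bundle over $\mathcal D$ in $\cX'$. Then $D(\cX')=\langle D(\mathcal D),D(\cX)\rangle$.
\end{Lemma}

\begin{proof}
On the common blowup, let $A_{a,b}$ be the copy of $D(\mathcal D)$ supported on the exceptional $\bP^2\times\bP^1$-bundle and twisted by $\cO(a,b)$. Orlov's formulas give
\[
\langle A_{-2,-2},A_{-2,-1},A_{-1,-1},A_{-1,0},D(\cX)\rangle=\langle A_{-3,-1},A_{-2,-1},A_{-1,-1},D(\cX')\rangle .
\]
On the left, mutate $D(\cX)$ past $A_{-1,0}$. Then move $A_{-1,0}$ to the front by the Serre functor, which turns it into $A_{-3,-1}$. Finally mutate $A_{-2,-2}$ past the next two components, and compare with the right side.
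\end{proof}

\begin{Lemma}\label{lem:Dan}
Let $f\colon X'\to X$ be a projective birational morphism of smooth varieties with fibres of dimension at most one, equivariant for a connected group. Then $f$ is a composition of blowups along smooth invariant centres of codimension two, one for each exceptional prime divisor $E$. If the general fibre of $E\to f(E)$ is connected, the corresponding centre is the normalization of $f(E)$.
\end{Lemma}

\begin{proof}
The factorization is Danilov's theorem \cite[Theorem 1]{Dan}. The centres are invariant because the exceptional divisors are. Each centre is finite over $X$, since otherwise $f$ would have a fibre of dimension at least two. The last assertion follows because $E\to f(E)$ factors through the centre.
\end{proof}

\subsection{Variation of GIT in the canonical direction}
Let a connected reductive group $G$ act on a projective scheme $\overline T$. A \emph{class} is a $G$-linearized $\bQ$-line bundle. We write $\mu_\lambda(L)$ for the Hilbert--Mumford weight of $L$ at a given point. The sign is chosen so that the point is $L$-unstable exactly when $\mu_\lambda(L)>0$ for some one-parameter subgroup $\lambda$. We use this numerical criterion for semiample classes too.

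\begin{Def}
Let $L$ be semiample. An \emph{$L$-quotient} is a stack $[\overline T^{ss}(L+\epsilon A)/G]$, with $A$ ample and $0<\epsilon\ll1$, such that all semistable points are stable.
\end{Def}

Stability is governed by finitely many polyhedral conditions \cite{DH}. Hence an $L$-quotient contains the $L$-stable points, consists of $L$-semistable points, and is unchanged by a small perturbation of $A$. Its preimage under an equivariant morphism of projective schemes is again an $L$-quotient.

For a primitive one-parameter subgroup $\lambda$, let $G_\lambda$ be its centralizer. A subscript $w$ denotes the objects of $\lambda$-weight $w$.

\begin{Prop}\label{prop:vgit}
Let $T\subset\overline T$ be smooth, open and invariant, and let $L,N$ be semiample classes. Assume that:
\begin{enumerate}
\item[(i)] $N=cL+aK_T$ on $T$, with $a,c>0$;
\item[(ii)] at each point of $\overline T\smallsetminus T$ some $\lambda$ has $\mu_\lambda(L)>0$ and $\mu_\lambda(N)>0$;
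\item[(iii)] if $\lambda\ne1$ fixes a point of $T$, some class on $\overline T$ has nonzero $\lambda$-weight there.
\end{enumerate}
Then a general ample class $A$ defines an $L$-quotient $\cX_L$ and an $N$-quotient $\cX_N$, and $D(\cX_L)$ decomposes into $D(\cX_N)$ and finitely many \emph{wall categories} $D([F/G_\lambda])_w$. Here $F$ is open in a component of $T^\lambda$ on which $K_T$ has nonzero weight, and $[F/(G_\lambda/\lambda)]$ is a projective stack. Either of $\cX_L,\cX_N$ may be prescribed.
\end{Prop}

\begin{proof}
Join $L_0=c(L+\epsilon A)$ to $L_1=N+c\epsilon A$ by a segment of ample classes $L_\sigma$. On $T$ we have $L_\sigma=L_0+\sigma aK_T$. By (ii), all the semistable loci lie in $T$.

Up to conjugacy, finitely many nontrivial tori occur as maximal tori of stabilizers in $T$, and each has finitely many fixed components. On each component, (iii) says that classes surject onto the rational characters of the torus. So for general $A$ the characters of $L_0$ and $L_1$ are nonzero, and that of $L_0$ is not a multiple of that of $K_T$ when the rank exceeds one.

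At an $L_\sigma$-semistable point the character of $L_\sigma$ vanishes. Thus strictly semistable points occur only for finitely many $\sigma\in(0,1)$. The stabilizer of a closed strictly semistable orbit is reductive of rank one and has a character of infinite order, so its identity component is some $\lambda(\Gm)$. Moreover $L_0$ and $K_T$ have nonzero $\lambda$-weights of opposite signs.

By Luna's slice theorem, each wall is a disjoint union of elementary wall crossings. That is, the unstable strata on the two sides come from $\lambda$ and $\lambda^{-1}$, and have as common centre a component $F$ of the semistable $\lambda$-fixed locus. This $F$ is the semistable locus for $G_\lambda/\lambda$ in its closure, and the stabilizers in $G_\lambda/\lambda$ are finite. The sign condition says that $-K$ is relatively ample on the side of $L_0$. The decomposition is now \cite[Theorem 3.5.2]{BFK}; see also \cite{HL}. The last assertion follows by perturbing $A$.
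\end{proof}

\subsection{Products of projective spaces}
Let $\lambda\neq1$ be a one-parameter subgroup of $\PGL_3$. In eigencoordinates, the $\lambda$-invariant rational functions on $\bP^2$ form a field $\bC(\tau)$, where $\tau=u/v$ is a ratio of coprime monomials. Let $\bP_\lambda$ be the $\tau$-line. The group $G_\lambda/\lambda$, which is $\Gm$ or $\PGL_2$, acts on it.

\begin{Def}
A smooth $\PGL_3$-variety $T$ has \emph{small fixed loci} if, for every $\lambda\ne1$, each component of $T^\lambda$ on which $K_T$ has nonzero weight is $G_\lambda$-equivariantly an open subset of some $\bP_\lambda^a\times\Sym^d\bP_\lambda$ with $d\le3$.
\end{Def}

\begin{Prop}\label{prop:prod}
\begin{enumerate}
\item Every projective open substack of $[X/G]$ satisfies \textup{(E)} in the following cases:
\begin{enumerate}
\item $X$ is a product of projective spaces and $G=\Gm$;
\item $X=(\bP^1)^a\times\Sym^d\bP^1$ with $d\le3$, and $G=\SL_2$ or $\PGL_2$;
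\item $X=(\bP^2)^k$ and $G=\PGL_3$.
\end{enumerate}
\item If $G=\PGL_3$ and $T$ has small fixed loci, the wall categories in Proposition~\ref{prop:vgit} satisfy \textup{(E)}.
\end{enumerate}
\end{Prop}

\begin{proof}
We first show that a nonempty projective open substack $[U/G]$ is a GIT quotient. Choose sections $\sigma_j$ of an ample bundle on its coarse space whose nonvanishing loci form an affine cover. Extend the bundle to a class $L$ on $X$ such that the $\sigma_j$ extend and vanish on all divisors in $X\smallsetminus U$. The affine set $U_{\sigma_j}$ has complement of codimension at least two in $X_{\sigma_j}$, so the two are equal. In particular $L$ has positive degree on each factor. Thus $L$ is ample and $U$ is a saturated open subset of $X^{ss}(L)$. Properness gives $U=X^{ss}(L)$. We may take $L$ general.

We prove (1a), (1b), (2), (1c) in this order. In each case of (1) we induct on the number of factors, and we may assume $\dim X>\dim G$. In (1b) it suffices to treat $\SL_2$, since the category for $\PGL_2$ is an orthogonal summand.

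Increase $a$ until $N=L+aK_X$ has degree zero on one factor. Then $N$ comes from a general ample class on the product $X'$ of the other factors. Condition (iii) holds on both $X$ and $X'$. In (1a) this is because of the characters of $G$, and in (1b) because both products have a factor of odd dimension. In (1c) it holds away from the small diagonal, which is always unstable and which we remove. Hence the $N$-quotient is a projective bundle over a projective open substack of $[X'/G]$, and satisfies (E) by induction.

It remains to treat the wall categories. In (1a) and (1b) they are derived categories of products of projective spaces. In (2), if $G_\lambda$ is a torus, a wall category is $D([F/\Gm])$. If $G_\lambda\cong\GL_2$, it is the even or odd summand of $D([F/\SL_2])$. So (2) follows from (1a) and (1b). Finally $(\bP^2)^k$ has small fixed loci, which gives (1c).
\end{proof}

\subsection{Kuga--Sato stacks}
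Let $\cG\to\Mb_{1,1}$ be the smooth locus of the universal curve, and let $\cG^r$ be its $r$-th fibre power.

\begin{Def}
A \emph{Kuga--Sato stack of rank $r$} is a projective stack over $\Mb_{1,1}$ with an isomorphism to $\cG^r$ over $\mathcal M_{1,1}$ that extends to an isomorphism in codimension one.
\end{Def}

The Hassett stack $\cH_{r+1}$ is an example. Its locus of irreducible curves is $\cG^r$, and its other points are cycles with at least two nodes.

\begin{Prop}\label{prop:KS}
Any two Kuga--Sato stacks of the same rank are derived equivalent.
\end{Prop}

\begin{proof}
A positive definite rational quadratic form $Q$ on $\bZ^r$ defines a symmetric $\bQ$-line bundle $L_Q$ on $\cG^r$. Apply Mumford's construction \cite[Chapter VI]{FC}, \cite{Kun} to the Delaunay decomposition of $Q$. It gives a normal compactification $P_Q$ of $\cG^r$, representable and projective over $\Mb_{1,1}$, on which $L_Q$ is relatively ample. Near the cusp, $P_Q$ is formally the quotient by $\bZ^r$ of the toric variety whose fan is the cone over the decomposition. The vertices are the lattice points, so $P_Q\smallsetminus\cG^r$ has codimension at least two.

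Let $\cX$ be a Kuga--Sato stack, and choose an ample class on its coarse space. Its restriction to the generic fibre is symmetric, because the generic automorphism of $\Mb_{1,1}$ acts by $-1$. The generic elliptic curve has no complex multiplication, and the fibres of $\cG^r$ are irreducible. So the class is some $L_Q$, up to a pullback from $\Mb_{1,1}$. Taking relative Proj identifies the relative coarse space of $\cX$ with $P_Q$. Thus $P_Q$ has quotient singularities, the Delaunay decomposition is a triangulation, and $\cX$ is the canonical smooth stack over $P_Q$.

Join two such forms by a general segment. It crosses finitely many walls of Voronoi's second decomposition. At a general point of a wall, each maximal cell that is not a simplex has $r+2$ vertices, and the two sides use its two triangulations \cite{Vor}. So, locally over the model at the wall, the two sides differ by a toric flip. It is crepant, since all rays are generated at height one. By \cite[Theorem 4.2]{Kaw1}, pulling back and pushing forward through the normalized fibre product of the canonical stacks is locally an equivalence. This functor is defined globally and commutes with flat base change, so it is an equivalence.
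\end{proof}

\section{Points and Cubics in the Plane}\label{sec:plane}

From now on $G=\PGL_3$.

\subsection{Mild schemes}\label{sub:mild}
Let $B_r$ be Kleiman's iterated blowup \cite{Kle}. A point $b\in B_r$ is a sequence of $r$ point blowups $\pi\colon S_b\to\bP^2$, and $B_{r+1}\to B_r$ is the universal surface. The variety $B_r$ is smooth and projective. Let $p_i\in\bP^2$ be the image of the $i$-th centre, $H_i$ the corresponding hyperplane class on $B_r$, and $E_i\subset S_b$ the total transform of the $i$-th exceptional curve.

\begin{Def}
A \emph{fat point} is a scheme $V(\fm_p^2)\subset\bP^2$. A finite subscheme of $\bP^2$ is \emph{mild} if each connected component is curvilinear or a fat point.
\end{Def}

Let $B_r^m\subset B_r$ be the open set where the centres over each point of $\bP^2$ either lie on the strict transforms of one smooth branch, or are three in number. There $\pi_*\cO(-\sum E_i)$ is the ideal of a mild scheme $Z$ of length $r$. The resulting map from $B_r^m$ to the mild locus of the Hilbert scheme is proper. A point of its fibre consists of an ordering $(p_i)$ of the cycle of $Z$ and, for each fat point with labels $i<j<k$, the two directions $p_ip_j$ and $p_ip_k$. Locally, $B_r^m$ is the normalized graph of these data. In particular, the order of the blowups matters only at fat points.

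Put $L_d=\det H^0(\cO_Z(d))$, and let $\Delta$ be the sum of the divisors $p_i=p_j$. Computing in codimension one gives
\begin{equation}\label{eq:K}
L_d=d\sum H_i-\Delta,\qquad K_{B_r^m}=-L_3 .
\end{equation}

We use the following standard fact \cite{EP}. If $|Z|\le2d+1$, then $H^1(I_Z(d))\ne0$ if and only if $Z$ has $d+2$ collinear points. If $|Z|=2d+2$, the only additional case is that $Z$ lies on a conic.

\begin{Rmk}\label{rmk:fat}
Suppose that $Z=V(\fm_p^2)\sqcup Z'$ has length eight and no five collinear points. Then no conic singular at $p$ contains $Z'$. Otherwise one of its lines would meet $Z'$ in length at least three.
\end{Rmk}

\subsection{Stability}\label{sub:stab}
Let $2\le r\le8$. Let $\overline B$ be the closure of the graph of $b\mapsto(Z,H^0(I_Z(4)))$ in the product of $B_r$, the Hilbert scheme and a Grassmannian. Each point of $\overline B$ carries a scheme $Z$ and a subspace $W\subset H^0(I_Z(4))$ of codimension $r$ in $V_4$. Let $L$ be the Pl\"ucker class. Where $Z$ is mild and has no six collinear points, $\overline B$ coincides with $B_r^m$ and $L=L_4$.

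Given $p\in\ell$, choose coordinates with $p=[0:0:1]$ and $\ell=\{x=0\}$. We write $\mu_\ell$, $\mu_p$, $\mu_{p\ell}$ for the weights of the subgroups that give $(x,y,z)$ the weights $(1,0,0)$, $(1,1,0)$, $(2,1,0)$. For the Pl\"ucker class of a space of forms, $\mu$ is the total weight of its initial space of lowest weight terms, minus its dimension times the average weight of a monomial. In particular:
\begin{itemize}
\item $\mu_\ell(H_i)$ is $1/3$ if $p_i\in\ell$, and $-2/3$ otherwise;
\item $\mu_p(H_i)$ is $2/3$ if $p_i=p$, and $-1/3$ otherwise;
\item for the hyperplane class $H_s$ on curves $s$ of degree $e$, we have $\mu_\ell(H_s)=\operatorname{ord}_\ell s-e/3$ and $\mu_p(H_s)=\operatorname{mult}_ps-2e/3$.
\end{itemize}

\begin{Lemma}\label{lem:unst}
Consider a point of $\overline B$.
\begin{enumerate}
\item[(a)] If $|Z\cap\ell|\ge5$, then $\mu_\ell(L)>0$.
\item[(b)] If $Z$ is not mild at $p$, then $\mu_p(L)>0$.
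\end{enumerate}
Suppose next that $r=8$ and that $Z$ has no five collinear points.
\begin{enumerate}
\item[(c)] If $|Z\cap\ell|=4$ and $Z$ lies on a cubic $x^2m$, then $\mu_\ell(L)>0$.
\item[(d)] If $|Z\cap\ell|=4$ and $Z$ contains a fat point at $p\in\ell$, then $\mu_{p\ell}(L)>0$.
\item[(e)] If $Z$ is not mild at $p$, and $|Z\cap q|=7$ for a conic $q$ that is smooth at $p$ with tangent $\ell$, then $\mu_{p\ell}(L)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\nu_j$ be the dimension of the image of $x^jV_{4-j}$ in $V_4/W$. Then $\mu_\ell(L)=4r/3-\sum_{j=1}^4\nu_j$. In (a) we have $W\subset xV_3$, so $\sum\nu_j\le3(r-5)+1<4r/3$. In (c) we have $W=H^0(I_Z(4))$, so $\sum\nu_j\le4+3+2+1<32/3$.

In (b), the scheme $Z\cap V(\fm_p^j)$ has length at least $1,3,4,4$ for $j=1,2,3,4$. Filtering by the order at $p$ gives $\mu_p(L)\ge8r/3-(4r-12)>0$.

In (d) and (e) we have $\dim W=7$, and we must show that the total weight exceeds $28$. Set $z=1$. In (d), a six-dimensional subspace of $W$ lies in $x\fm_p$. Its weight is at least $3+4+4+5+5+6=27$, and the remaining weight is at least $2$.

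In (e), $W$ contains $q\cdot\langle y,x,y^2,xy,x^2\rangle$, which has weights $3,4,4,5,6$. Every element of $W$ lies in $\fm_p^2$ and vanishes to order three at $p$ along $q$, so it has weight at least $3$. The only monomials of weight $3$ are $xy$ and $y^3$. The total is therefore at least $22+3+4=29$.
\end{proof}

Call $Z$ \emph{good} if it is mild, has no five collinear points and, when $r=8$, is not as in (c). Good schemes define an open set $B^\circ$ in both $B_r^m$ and $\overline B$. It contains all $L$-semistable points.

Fix a small general perturbation $L'=L+\sum\delta_iH_i$ with $\delta_i>0$, and an $L'$-quotient $[B^s/G]$ of $\overline B$. Its existence follows from condition (iii), which is checked in Lemma~\ref{lem:fixed} below. It is also an $L$-quotient.

For $r=8$, the set $B^s$ is the whole $L'$-semistable locus. Indeed, otherwise some $\lambda\neq1$ fixes a good point with $L'$-weight zero. As the $\delta_i$ are general, every $H_i$ has weight zero there. Then $\lambda$ has weights proportional to $(1,0,-1)$ and $Z$ is supported at the middle fixed point. An invariant curvilinear scheme at that point lies on a line, which is a contradiction. So for $r=8$, membership in $B^s$ depends only on $(Z,p_1,\dots,p_8)$. We call such data \emph{stable}.

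\subsection{The ninth point}\label{sub:ninth}
Let $r=8$ and let $S\to B^\circ$ be the universal surface. Let $D_{ijk}\subset B^\circ$ be the locus where the points labelled $i<j<k$ form a fat point. It is smooth of codimension two. Over it, the $(-3)$-curves $E_i-E_j-E_k$ form a $\bP^1$-bundle $\Gamma_{ijk}\subset S$. These bundles are pairwise disjoint.

\begin{Lemma}\label{lem:ninth}
There is a standard flip $S\dashrightarrow S'$ that replaces each $\Gamma_{ijk}$ by the $\bP^2$-bundle of one-dimensional quotients of $\fm_p^2/\fm_p^3$, where $p$ is the fat point. The variety $S'$ is smooth and projective over $B^\circ$. It carries a family of schemes $Z^+\supset Z$ of length nine extending $Z\cup\{p_9\}$, and $K_{S'}=-\det H^0(\cO_{Z^+}(3))$.
\end{Lemma}

\begin{proof}
The map $\pi^*I_Z\to\cO(-\sum E_i)$ is surjective exactly outside the $\Gamma_{ijk}$. Its zero scheme has codimension three and is locally defined by three equations. It is generically reduced: for $I_Z=(x(x-a),xy,y(y-c))$ and $y=xt$, the equations are $x-a$, $xt$ and $t(xt-c)$. So the zero scheme is the reduced union of the $\Gamma_{ijk}$. Their normal bundle is therefore $(\fm_p^2/\fm_p^3)^\vee\otimes\cO(-\sum E_i)$, which is $\cO(-1)^3$ on each fibre.

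Blow up the $\Gamma_{ijk}$ and contract the exceptional divisors in the other direction. This gives a smooth algebraic space $S'$. On the blowup, $I_Z$ has an invertible quotient which is constant along the contracted curves. It descends to $S'$ and defines $Z^+$. The formula for $K_{S'}$ follows from \eqref{eq:K} in codimension one.

For projectivity, choose $\alpha_1>\dots>\alpha_8>\alpha_1/2$ and take the strict transform of $-\sum\alpha_iE_i$. On lines in the new planes it has degree $\alpha_j+\alpha_k-\alpha_i$. On the other components of fibres of $S'\to B^\circ\times\bP^2$, its degree has the form $\alpha_a$ or $\alpha_a-\alpha_b$ with $a<b$. So it is relatively ample.
\end{proof}

\subsection{Marked cubics}
For $2\le r\le8$ put $X=B^\circ$ and $\cV=H^0(\cO_Z(3))$. For $r=9$ put $X=S'$ and $\cV=H^0(\cO_{Z^+}(3))$; in this case $\overline B$, $B^s$, $L$ and $Z$ still refer to the first eight points. In all cases $K_X=-\det\cV$. Let $\phi\colon V_3\otimes\cO_X\to\cV$ be evaluation, and set
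\[
Y=\{\phi(s)=0\}\subset X\times\bP(V_3),\qquad R=\{\xi\circ\phi=0\}\subset\bP(\cV^\vee).
\]

\begin{Prop}\label{prop:smooth}
Both $Y$ and $R$ are smooth of the expected dimension, and $K_Y=(r-10)H_s$.
\end{Prop}

\begin{proof}
Either zero locus fails to be transversal only if, at some point of $X$, there are nonzero $s$ and $\xi$ such that $\phi(s)=0$, $\xi\circ\phi=0$, and $\xi$ kills every derivative of $\phi(s)$ along $X$. Suppose that this happens.

A germ of a vector field $v$ near the marked points gives a tangent vector to $X$, because the construction of $X$ is analytically local on $\bP^2$. The corresponding derivative of $\phi(s)$ is the restriction of $v(s)$. Hence $\xi$ factors through $H^0(\cO_{Z''}(3))$, where $Z''$ is the intersection of the marked scheme with the singular scheme of $s$. In particular $H^1(I_{Z''}(3))\ne0$.

The singular scheme of a reduced cubic has length at most four. So $s=x^2m$ and $Z''\subset V(x^2)$. Put $\ell=\{x=0\}$ and $a=|Z''\cap\ell|$. The residual scheme of $Z''$ with respect to $\ell$ lies on $\ell$ and has length $a'\le a$. The residual exact sequence shows that $a\ge5$ or $a=a'=4$. For $r\le8$, both cases contradict goodness. For $r=9$, both give $|Z\cap\ell|\ge4$, since $Z$ has colength one in $Z^+$. As $Z\subset V(x^2m)$, this again contradicts goodness.

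The formula for $K_Y$ is adjunction.
\end{proof}

\subsection{Fixed loci}

\begin{Lemma}\label{lem:fixed}
Let $k\ge2$. Let $T$ be a smooth invariant open subset of $B_k$, or of an incidence scheme
\[
\Big\{(b,s)\in B_k\times\bP(V_e)\ :\ \pi^*\operatorname{div}(s)\ge\sum_{i\in I}E_i\Big\},\qquad e\le3 .
\]
Then $T$ has small fixed loci, and classes from $B_2$ suffice for condition \textup{(iii)} of Proposition~\ref{prop:vgit}. The same holds for $Y$ when $r=9$.
\end{Lemma}

\begin{proof}
If $H_1$ and $H_2$ have weight zero at a fixed point, then $\lambda$ has weights proportional to $(1,0,-1)$ and $p_1=p_2$ is the middle fixed point. The exceptional divisor of $B_2$ then has nonzero weight. This gives (iii).

The map $B_{k+1}^\lambda\to B_k^\lambda$ is smooth and proper. A pointwise fixed curve in $S_b$ is its source or sink, so taking limits of orbits identifies the curve with $\bP_\lambda$, also in families. By induction, each component of $B_k^\lambda$ is a product $\bP_\lambda^a$, with coordinates $\tau_1,\dots,\tau_a$. Stratify it by the coincidences among $0,\infty,\tau_1,\dots,\tau_a$, omitting $0$ and $\infty$ when $G_\lambda\cong\GL_2$. Along a stratum the blowups have constant combinatorial type.

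A form of given $\lambda$-weight is a fixed monomial times a binary form $g(u,v)$ of fixed degree at most three. Its order along a pointwise fixed curve does not depend on $g$. Any other exceptional curve lies over some $\tau_0\in\{0,\infty,\tau_i\}$, and the order along it is an increasing function of $\operatorname{ord}_{\tau_0}g$. So over a stratum the incidence condition is either impossible, or says that $g$ is divisible by a certain product $g_0$ of powers of $u$, $v$ and the $u-\tau_iv$. The closure of the resulting locus is the product of the closure of the stratum with the projective space of quotients $g/g_0$. This has the required form, and each component of $T^\lambda$ is open in such a closure.

Now let $r=9$. Suppose that a component of $S^\lambda$ meets $\Gamma_{ijk}$ without lying in it. Then $\lambda$ is not scalar on $T_p\bP^2$, since otherwise all normal weights of $\Gamma_{ijk}$ would be nonzero. So the three normal weights are distinct, as are the two normal weights on the other side of the flip. The component thus meets the flipped loci in divisors, and is unchanged by the flip. The previous argument therefore covers the components of $Y^\lambda$ that do not lie over the new $\bP^2$-bundles.

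Consider a component over one of these bundles, on which $s$ has nonzero weight. If $\lambda$ is not scalar on $T_p\bP^2$, the ninth point is one of three fixed points of the plane. It imposes the vanishing of the coefficient of $x^2z$, $xyz$ or $y^2z$ in $s\in\fm_p^2$. For $xyz$ this is automatic. The other two monomials are vertices of the Newton polygon of cubics singular at $p$, so the condition is again of the divisibility type above.

If $\lambda$ is scalar on $T_p\bP^2$, then $s\in\fm_p^3$ and the ninth point contributes a factor $\Sym^2\bP_\lambda$. The five points away from $p$ are not collinear, so $\deg g_0\ge2$. All other factors are therefore lines.
\end{proof}

\section{Exceptional Collections}\label{sec:main}

In every application of Proposition~\ref{prop:vgit} below, Lemma~\ref{lem:fixed} gives condition (iii), and Proposition~\ref{prop:prod}(2) shows that the wall categories satisfy (E). So we only have to find $N$, check (i) and (ii), and prove (E) for the $N$-quotient. A superscript $s$ denotes the part of a variety over the stable locus.

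\subsection{Configurations of at most eight points}

\begin{Prop}\label{prop:B}
For $2\le r\le8$, the stacks $[B^s/G]$ and $[R^s/G]$ satisfy \textup{(E)}.
\end{Prop}

\begin{proof}
Let $T\subset\overline B$ be the locus where $Z$ is mild and has no six collinear points. By \eqref{eq:K}, we have $L'+K_T=N$ with $N=\sum(1+\delta_i)H_i$. Condition (ii) follows from Lemma~\ref{lem:unst}(a),(b), since $6>2r/3$ and $4>r/3$.

No three points coincide in an $N$-stable configuration. So the $N$-quotient is the blowup of a GIT quotient of $(\bP^2)^r$ along the diagonals $p_i=p_j$, which meet transversally. That GIT quotient and all intersections of these diagonals are projective open substacks of stacks $[(\bP^2)^k/G]$. Proposition~\ref{prop:prod} gives (E) for $[B^s/G]$.

For $r\le7$ the variety $R$ is empty. For $r=8$, a good scheme has $H^1(I_Z(3))\ne0$ exactly when it lies on a conic. A singular conic would put $Z$ in case (a) or (c) of Lemma~\ref{lem:unst}, so the conic is smooth and $h^1=1$. Thus $[R^s/G]$ is a projective open substack of $[(\bP^1)^8/\PGL_2]$, and Proposition~\ref{prop:prod} applies.
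\end{proof}

\subsection{Special configurations of eight points}
The case $r=9$ requires four auxiliary varieties, each carrying a mild scheme $Z$ of length eight. For $b\in B_8^m$, let $Z_k\subset Z$ be the scheme defined by the first $k$ centres.
\begin{itemize}
\item $T_1$ consists of the pairs $(p,b')\in\bP^2\times B_5^m$ such that $p$ is not in the scheme $Z'$ of $b'$, and $Z=V(\fm_p^2)\sqcup Z'$ has no six collinear points.
\item $T_2$ consists of the pairs $(b,\ell)$ with $b\in B_8^m$, $H^1(I_Z(3))=0$, and $\ell$ a line containing $Z_4$.
\item $T_3$ consists of the pairs $(b,q)$ with $b\in B_8^m$, no five collinear points in $Z$, and $q$ a reduced conic containing $Z_7$.
\item $T_4$ consists of the triples $(p,b',q)$ with $(p,b')\in T_1$ and $q$ a conic containing $p$ and $Z'$. We require that $Z$ has no five collinear points, and that $|Z\cap\ell|\le3$ for all lines $\ell$ through $p$.
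\end{itemize}
In $T_4$ the conic is smooth at $p$, by Remark~\ref{rmk:fat}. All these incidence conditions are transversal by the argument of Proposition~\ref{prop:smooth}, since the singular scheme of the curve has length at most one. So the $T_a$ are smooth, and Lemma~\ref{lem:fixed} applies to them.

\begin{Prop}\label{prop:special}
For any labelling of the eight points, the stacks $[T_a^s/G]$, $1\le a\le4$, satisfy \textup{(E)}.
\end{Prop}

\begin{proof}
Let $\overline T_a$ be the closure of $T_a$ after adjoining $Z$ and $W=H^0(I_Z(4))$ to the data. For $T_2$ also adjoin the pencil $H^0(I_Z(3))$, and write $L_3$ for its Pl\"ucker class. The stable part of $\overline T_a$ is an $L$-quotient. Letters (a)--(e) refer to Lemma~\ref{lem:unst}. For $T_1$ and $T_4$, put $M_d=\det H^0(\cO_{Z'}(d))$, and let $H_p$ be the hyperplane class of $p$.

\smallskip\noindent\emph{The variety $T_1$.}
Here $K=-3H_p-M_3$ and $L=9H_p+M_4$. Take $N=L+K=6H_p+\sum_{j=1}^5H_j$. If $Z$ is not mild at a point, that point carries weight at least $4>11/3$. If $Z$ is mild with six collinear points, their line carries weight at least $10>22/3$. With (a) and (b), this gives (ii). The $N$-quotient is empty, since $6>11/3$.

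\smallskip\noindent\emph{The variety $T_2$.}
The isomorphism $V_3/\ell V_2\cong H^0(\cO_{Z_4}(3))$ shows that the latter has determinant $6H_\ell$. Adjunction gives $K=-L_3-2\sum_{j\le4}H_j+7H_\ell$. Take
\[
N=2L+K=L_3+2\sum_{k\ge5}H_k+7H_\ell .
\]
A boundary point falls under one of three cases. In each, the weight of $L_3$ is nonnegative, because all cubics through $Z$ contain the relevant line or are singular at the relevant point.
\begin{itemize}
\item If $|Z\cap\ell|\ge5$, then some $p_k$ with $k\ge5$ lies on $\ell$. So $\mu_\ell(N)\ge-10/3+14/3>0$, and (a) applies.
\item If $|Z\cap\ell|=4$ and $H^1(I_Z(3))\ne0$, then the residual scheme lies on a line $\ell'$. This is the line with five collinear points if there is one. So $\mu_{\ell'}(N)\ge8/3-7/3>0$, and (a) or (c) applies to $\ell'$.
\item If $Z$ is not mild at $p$, then (b) applies. For $p\notin\ell$, all four $p_k$ equal $p$, and $\mu_p(N)\ge16/3-14/3>0$. For $p\in\ell$, at least one does, and $\mu_p(N)\ge-2/3+7/3>0$.
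\end{itemize}
This proves (ii). The first inequality also shows that, at an $N$-semistable point, the residual scheme $Z^\flat$ is disjoint from $\ell$. It is mild and not collinear.

We claim that $N$-semistable points are stable. Otherwise there is a semistable point fixed by some $\lambda\ne1$. Choose eigencoordinates with $\ell=\{z=0\}$ and weights $(\alpha,\beta,0)$, where $\gcd(\alpha,\beta)=1$. If $w$ is the total weight of the pencil of conics through $Z^\flat$, then
\[
0=\mu_\lambda(N)=w-\tfrac53(\alpha+\beta).
\]
So $3$ divides $\alpha+\beta$, and hence $\alpha\beta\ne0$. Thus $Z^\flat$ is supported at the origin. Up to exchanging $x$ and $y$, its ideal is $(y-cx^k,x^4)$ with $c\neq0$ and $k\in\{2,3\}$. Then $(\alpha,\beta)=\pm(1,k)$, which forces $k=2$. But then $w=\pm6$, whereas $\frac53(\alpha+\beta)=\pm5$. This proves the claim.

The class $N$ does not involve $p_1,\dots,p_4$. So the $N$-quotient is a $(\bP^1)^4$-bundle over a smooth proper two-dimensional stack $\Sigma$, which parametrizes $\ell$ and the other four points. Its coarse space is a rational surface with quotient singularities. Stabilizers are trivial unless $p_5,\dots,p_8$ lie on a line as a set, which happens in codimension at least two. Thus $\Sigma$ is the canonical stack of its coarse space. By Ishii and Ueda \cite{IU}, $D(\Sigma)$ decomposes into exceptional objects and the derived category of the minimal resolution. A smooth projective rational surface satisfies (E), so $\Sigma$ does too.

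\smallskip\noindent\emph{The variety $T_3$.}
The isomorphism $V_3/qV_1\cong H^0(\cO_{Z_7}(3))$ shows that the latter has determinant $3H_q$. Adjunction gives $K=-L_3-\sum_{j\le7}H_j+4H_q$. Take $N=L+K=H_8+4H_q$. On $\overline T_3$ we have $q\fm_{p_8}\subset I_Z$, so $|Z\cap q|\ge7$. At a boundary point, use the first of the following cases that applies.
\begin{itemize}
\item If $|Z\cap\ell|\ge5$, or if $q$ is the double of a line $\ell$, then $\ell\subset q$. So $\mu_\ell(N)\ge4/3-2/3>0$, and (a) or (c) applies.
\item If $Z$ is not mild at a singular point $p$ of $q$, then $\mu_p(N)\ge8/3-1/3>0$, and (b) applies.
\item If $Z$ is not mild at a smooth point $p$ of $q$, with tangent $\ell$, then $p_8=p$. So $\mu_{p\ell}(H_8)=1$ and $\mu_{p\ell}(H_q)=0$, and (e) applies.
\end{itemize}
This proves (ii). The same weights show that at an $N$-semistable point $q$ is smooth and $p_8\notin q$. So the $N$-quotient is an open substack of $[(\bP^1)^7\times\Sym^2\bP^1/\PGL_2]$, and Proposition~\ref{prop:prod} applies.

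\smallskip\noindent\emph{The variety $T_4$.}
Write $kp$ for the length $k$ subscheme of $q$ at $p$. The cotangent line of $q$ at $p$ has class $H_q-H_p$. Our collinearity conditions give isomorphisms
\[
V_3/qV_1\cong H^0(\cO_{Z'+2p}(3)),\qquad V_4/qV_2\cong H^0(\cO_{Z'+4p}(4)).
\]
Taking determinants gives $M_3=2H_q-5H_p$ and $M_4=-10H_p$. Hence $L=-H_p$, and adjunction gives $K=-H_p-(M_4-M_3)=4H_p+2H_q$. Take
\[
N=(4+\delta)L+K=2H_q+\delta L,\qquad0<\delta\ll1 .
\]
On $\overline T_4$ we have $q\fm_p\subset I_Z$. A boundary point either falls under a case listed for $T_3$, or has $|Z\cap\ell|=4$ for a line $\ell$ through $p$. In the latter case $\ell\subset q$ and (d) applies. In all cases the destabilizing subgroup has $\mu(H_q)\ge0$, which proves (ii). On the $N$-quotient $q$ is smooth. So it is an open substack of $[(\bP^1)^6/\PGL_2]$, and Proposition~\ref{prop:prod} applies.
\end{proof}

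\begin{Cor}\label{cor:X9}
For $r=9$, the stack $[X^s/G]$ satisfies \textup{(E)}.
\end{Cor}

\begin{proof}
The stack $[S^s/G]$ is obtained from a $\bP^2$-bundle over $[B^s/G]$ by blowing up eight sections in turn. Each $D_{ijk}^s$ is a $\bP^1\times\bP^1$-bundle over $T_1^s$. Apply Lemma~\ref{lem:flip} and Propositions~\ref{prop:B} and~\ref{prop:special}.
\end{proof}

\subsection{The residual variety}
For $r=9$, the general point of $R$ is the base scheme of a pencil of cubics. We study $R$ by forgetting the ninth point.

\begin{Prop}\label{prop:R}
For $r=9$, the stack $[R^s/G]$ satisfies \textup{(E)}.
\end{Prop}

\begin{proof}
Let $C\subset B^s$ be the degeneracy scheme of $V_3\to H^0(\cO_Z(3))$. It is isomorphic to the variety $R^s$ for $r=8$. So it is smooth of codimension three, it parametrizes eight points on a smooth conic $q$, and $[C/G]$ satisfies (E). Let $\widehat B$ be the blowup of $B^s$ along $C$. Then $[\widehat B/G]$ satisfies (E). We will apply Lemma~\ref{lem:Dan} to a morphism $f\colon R^s\to\widehat B$.

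\smallskip\noindent\emph{Step 1: away from $C$.}
Here the cubics through $Z$ form a pencil $U$. Let $\mathcal L$ be the kernel of $\cV\to H^0(\cO_Z(3))$. Then $R^s\subset S'$ is the zero scheme of $U\to\mathcal L$.

A fibre of $S'\to B^s$ consists of the strict transform of $S_b$ and one plane for each fat point $p$. The pencil does not vanish on the former. If it vanished on a plane, it would lie in $\fm_p^3$. The other five points would then lie on the common factor of two binary cubics, contradicting Remark~\ref{rmk:fat}. So the fibres of $R^s\to B^s$ have dimension at most one.

Over a reduced $Z$ whose pencil has no fixed curve, the fibre is the ninth base point. The same holds at the general point of a divisor $p_i=p_j$, where $S_b$ is a weak del Pezzo surface of degree one. Thus positive-dimensional fibres occur only in codimension at least two.

\smallskip\noindent\emph{Step 2: near $C$.}
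Here $S'=S$. After splitting off an isomorphism, $\phi$ is locally a map $(\beta,\eta)\colon\cO^3\to\cO^2$, where $\beta$ comes from $B^s$ and $C=\{\beta=0\}$. So $\widehat B$ is the closure of the graph of the pencil. Its exceptional divisor is $C\times\bP^2$, with $p\in\bP^2$ corresponding to the pencil $q\cdot H^0(\fm_p(1))$.

Over $C$ we have $\cO^3=qV_1$ and $\eta=\gamma\cdot\operatorname{ev}_{p_9}$, where $\gamma$ is the equation of the strict transform $\Gamma\subset S_b$ of $q$. The equations of $R$ are $\xi_0\beta+\xi_1\eta=0$. So on $R$ we can write
\[
\beta=\xi_1v,\qquad\eta=-\xi_0v
\]
for a vector $v$. The zero scheme of $v$ is $\{\beta=\gamma=0\}\times\bP^1$, which is a smooth divisor in the smooth variety $R$. Hence the ideal $(\beta)=\xi_1\cdot(v)$ is invertible, and we obtain $f$.

The fibre of $R^s$ over $b\in C$ is $S_b\cup(\Gamma\times\bP^1)$, glued along $\Gamma$. On $S_b$ the map $f$ is the blowdown to $\bP^2$. So $f$ is nonconstant on both components, and its fibres have dimension at most one. Since $R^s$ has pure dimension $16$, these descriptions of the fibres also show that $R^s$ is irreducible and that $f$ is birational.

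\smallskip\noindent\emph{Step 3: the exceptional divisors.}
Two divisors of $R^s$ lie over $C$. The family of the $S_b$ dominates $C\times\bP^2$. So the family of the $\Gamma\times\bP^1$ is contracted, and its image is the universal conic over $C$. The gluing curve is a section of this contraction, so the general fibre is connected. The corresponding centre is therefore the universal conic. Its quotient is a projective open substack of $[(\bP^1)^9/\PGL_2]$ and satisfies (E).

Away from $C$, adjunction gives $K_{R/B}=\mathcal L-\det U$. As $\mathcal L$ is a quotient of the pullback of $I_Z(3)$, this class is nonnegative on curves contracted in $B^s\times\bP^2$. On the other hand, every nontrivial fibre of a composition of smooth blowups contains a $K$-negative curve. So the pencil has a fixed curve wherever $f$ has a nontrivial fibre. There $Z$ meets a line in length four or a conic in length seven.

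Each of these conditions has codimension two among reduced schemes, and also among schemes with a single double point. Both fail for a general scheme with two double points, with a curvilinear triple point, or with a fat point. These are all the strata of $B^s$ of codimension at most two. So the image of any remaining exceptional divisor generically parametrizes reduced schemes. It is thus one of the following:
\begin{itemize}
\item the closure $D_I$ of the locus where the four points labelled by a set $I$ are distinct and collinear;
\item the closure $D_i\subset\widehat B$ of the locus where the seven points other than $p_i$ are distinct and lie on a smooth conic that avoids $p_i$.
\end{itemize}
The general fibre of $f$ over these loci is the line or the conic. So the remaining centres are their normalizations.

\smallskip\noindent\emph{Step 4: the remaining centres.}
On $D_I$ no fat point lies on the line, by Lemma~\ref{lem:unst}(d). So nothing changes near $D_I$ if the points labelled by $I$ are blown up first. This gives a finite birational map $T_2^s\to D_I$, which is therefore the normalization.

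Let $\widetilde D_i$ be the normalization of $D_i$. The conic $q$ is the fixed part of the pencil, so it is defined everywhere on $\widetilde D_i$. Conversely, $q$ and $p_i$ determine the pencil. Blowing up $p_i$ last gives a birational map $h\colon\widetilde D_i\dashrightarrow T_3^s$. By \S\ref{sub:mild}, it is an isomorphism except where three points labelled $i<j<k$ form a fat point $p$.

At such a point the source records the directions $p_ip_j$ and $p_ip_k$, while the target records $p_ip_j$ and $p_jp_k$. The conic is smooth at $p$ by Remark~\ref{rmk:fat}, so its secant direction $p_jp_k$ is regular. Thus $h$ is a projective morphism with fibres of dimension at most one.

In $T_3^s$, the locus where $i,j,k$ form a fat point is a $\bP^1$-bundle over $T_4^s$, smooth of codimension two. Near its general point we can write $p_k-p_j=ae_1$ and $p_i-p_j=ce_2$, where $e_1,e_2$ are independent vectors and $a,c$ are normal coordinates. Adjoining the direction $p_ip_k$ is the blowup of $(a,c)$. By Lemma~\ref{lem:Dan}, $h$ is a composition of blowups whose centres are isomorphic to these $\bP^1$-bundles.

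Proposition~\ref{prop:special} now gives (E) for $[\widetilde D_i/G]$ and for $[T_2^s/G]$. So the quotients of all centres of $f$ satisfy (E), and hence so does $[R^s/G]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}

\begin{Thm}\label{thm:KS}
Every Kuga--Sato stack of rank $r\le9$ satisfies \textup{(E)}.
\end{Thm}

\begin{proof}
By Proposition~\ref{prop:KS}, one example of each rank suffices. Weighted projective stacks satisfy (E) \cite[Theorem 2.12]{AKO}. This covers $\Mb_{1,1}=\mathcal P(4,6)$. The stack $\Mb_{1,2}$ is a weighted blowup of $\mathcal P(2,3,4)$ at a point \cite{Inc}, so it satisfies (E) by \cite[Theorem 1.1]{Li}.

Let $2\le r\le9$. We have shown that $[X^s/G]$ and $[R^s/G]$ satisfy (E). By Proposition~\ref{prop:smooth} and Theorem~\ref{thm:JL}, so does $[Y^s/G]$.

Choose an equivariant projective compactification $\overline Y$ of $Y$ that maps to $\overline B\times\bP(V_3)$. Since $Y$ is proper over $B^\circ$, it is the preimage of $B^\circ$. In particular $[Y^s/G]$ is an $L$-quotient. For $0<\delta\ll1$ put $L_\infty=H_s+\delta L$. Then
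\[
\delta L=L_\infty+\tfrac1{10-r}K_Y .
\]
A boundary point is destabilized for $L$ by Lemma~\ref{lem:unst}(a), (b) or (c). Every cubic through $Z$ then contains the relevant line, or is singular at the relevant point. So the same subgroup has $\mu(H_s)\ge0$. Proposition~\ref{prop:vgit}, applied to the pair $(L_\infty,\delta L)$, yields an $L_\infty$-quotient $\mathcal Y$ that satisfies (E).

It remains to see that $\mathcal Y$ is a Kuga--Sato stack. Its cubics are semistable, hence at worst nodal, and it contains every point of $Y$ with smooth cubic. The Weierstrass equation of the Jacobian, given by the Aronhold invariants, defines a morphism $\mathcal Y\to\Mb_{1,1}$.

Consider the open substack of $[Y/G]$ where the cubic is irreducible and at worst nodal, and no marked point is a node. Taking $p_1$ as origin, the classes
\[
p_2-p_1,\ \dots,\ p_r-p_1,\ \cO(1)-3p_1
\]
identify this substack with $\cG^r$.

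Its complement in $\mathcal Y$ has codimension at least two. Indeed, on a fixed nodal cubic a mild cluster of $k$ points at a node varies in dimension less than $k$. The dimension is zero for $k=1$, at most one for a curvilinear cluster, and two for a fat point with its directions. A ninth point adds at most one dimension. So the fibres over nodal cubics have dimension at most $r$, and dimension at most $r-1$ where a node is marked. Finally, reducible cubics have codimension two.

Since $\mathcal Y$ is proper, it has a divisor over the cusp. So it meets the irreducible fibre of $\cG^r$ there, and it is isomorphic to $\cG^r$ in codimension one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lower the weights $\mathbf a$ along a general path until their sum is less than one. At a wall $\sum_{i\in I}a_i=1$, the reduction morphism is the blowup of the smooth locus where the markings in $I$ coincide; see \cite[Proposition 4.5 and Remark 4.6]{Has} and \cite{GK}. Indeed, the inserted rational tail records the differences of the local coordinates of these markings, up to scale. The centre is a genus one Hassett stack with fewer markings. By induction,
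\begin{equation}\label{eq:Hassett}
D(\Mb_{1,\mathbf a})\text{ decomposes into }D(\cH_n)\text{ and copies of }D(\cH_m),\ m<n .
\end{equation}
For $n\le10$, all these components satisfy (E) by Theorem~\ref{thm:KS}.

Let $\mathbb E$ be the Hodge bundle. We have $K_{\Mb_{1,1}}=-10\,\mathbb E$ and $K_{\cG/\Mb_{1,1}}=\mathbb E$. Hence
\begin{equation}\label{eq:KH}
K_{\cH_m}=(m-11)\,\mathbb E .
\end{equation}
For $n\ge11$, the stack $\Mb_{1,\mathbf a}$ dominates $\cH_{11}$, so it has a nonzero holomorphic $11$-form. But the rational Chow motive of a smooth proper Deligne--Mumford stack with a full exceptional collection is a sum of Lefschetz motives \cite{MT}. Such a stack has no odd rational cohomology, so $\Mb_{1,\mathbf a}$ does not satisfy (E).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{K-theory of $\Mb_{1,n}$}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
The classes of a full exceptional collection $E_1,\dots,E_N$ form a basis of $K_0$ in which the Euler pairing is unitriangular. By base change, the functors $E_i\boxtimes(-)$ decompose $D(\Mb_{1,n}\times Y)$ into $N$ copies of $D(Y)$. The isomorphism follows from the additivity of K-theory.
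\end{proof}

In particular $K_i(\Mb_{1,n})\cong K_i(\bC)^N$ for all $i\ge0$ and $n\le10$.

\subsection{Eleven or more markings}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
Apply Theorem~\ref{thm:KS} to the components of \eqref{eq:Hassett} with $m\le10$. The statement about the canonical bundle is \eqref{eq:KH}.
\end{proof}

\end{document}
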